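\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\borel}{{\mathbf{\Delta}_1^1}}
\newcommand{\analytic}{{\mathbf{\Sigma}_1^1}}
\newcommand{\coanalytic}{{\mathbf{\Pi}_1^1}}
\newcommand{\cantorspace}{{{}^\omega 2}}
\newcommand{\pure}{\Vdash^*}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FU}{\mathfrak{U}}
\newcommand{\FN}{\mathfrak{N}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\BS}{\mathrm{BS}}

\begin{document}

\title{Equivalence Relations Which Are Borel on a Cube}
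\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From the consistency of $\mathsf{ZFC}$ alone, a model of $\mathsf{ZF+DC}$ is constructed in which every equivalence relation on $[\omega]^\omega$ whose classes are $\borel$ is $\borel$ on some cube $[X]^\omega$. No definability of the relation is assumed. The analogous statement holds there for the countable, $E_0$, Miller, and Laver ideals, and fails for the meager and null ideals. In particular, the Ramsey property for all sets does not imply the Baire property for all sets.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the following problem.

\medskip
\noindent\textbf{Question:} Fix a notion of largeness. Are large cardinals needed in order that \emph{every} equivalence relation with $\borel$ classes be $\borel$ on a large set?
\medskip

Largeness is measured by a $\sigma$-ideal $I$ on a Polish space whose forcing of $I^+$ $\borel$ sets is proper. Kanovei, Sabok, and Zapletal \cite{KSZ} asked whether each $\analytic$ equivalence relation with $\borel$ classes is $\borel$ on an $I^+$ $\borel$ set. Chan \cite{Chan} and Drucker \cite{Drucker} obtained a positive answer from sharps and from a measurable cardinal. Chan also removed the large cardinals for several classical ideals, and showed that in $L$ the statement fails for a $\mathbf{\Delta}_2^1$ relation, whatever the ideal. Chan and Magidor \cite{CM} then asked about arbitrary equivalence relations in models without choice. They gave a positive answer under a form of $\mathsf{AD}_\mathbb{R}$, and Neeman and Norwood \cite{NN} under $\mathsf{AD}^+$.

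The strongest form of the statement is Drucker's rectangular canonization, with the definability hypothesis dropped.

\begin{definition}
Let $I$ be a $\sigma$-ideal on a Polish space $P$. $\BS(I)$ asserts that for every $A \subseteq P \times \cantorspace$ with all sections $A_x$ $\borel$, and every $I^+$ $\borel$ set $B$, there is an $I^+$ $\borel$ set $C \subseteq B$ such that $A \cap (C \times \cantorspace)$ is $\borel$.
\end{definition}

Under $\BS(I)$, every equivalence relation on $P$ with $\borel$ classes is $\borel$ on an $I^+$ $\borel$ set. Let $I_\text{Ramsey}$ be the ideal of Ramsey null sets. A \emph{cube} is a set $[X]^\omega$ with $X \subseteq \omega$ infinite.

\medskip
\noindent\textbf{Main Theorem.} \textit{A generic extension of $L$ has an inner model $W$ of $\mathsf{ZF+DC}$, with $\omega_1^W = \omega_1^L$, in which the following hold.}

\textit{(1) $\BS(I_\text{Ramsey})$. Also $\BS(I)$ for the countable, $E_0$, Miller, and Laver ideals.}

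\textit{(2) No real is Cohen or random over $L$. For each of the meager and null ideals, some equivalence relation with $\borel$ classes is $\borel$ on no positive $\borel$ set, and some set is not measurable for that ideal.}
\medskip

The special case of (1) in which each section is empty or full says that every set is Ramsey. Mathias \cite{Mathias} proved the consistency of that statement from an inaccessible cardinal and asked whether the cardinal is needed; see \cite{DK}, and \cite{BL} for the same question about Laver measurability. Judah and Shelah \cite{JS} had obtained the Ramsey property for $\mathbf{\Delta}_3^1$ sets without it.

Canonizing relations takes more than the Ramsey property. The natural method is to choose codes for the sections on a large set by uniformization. That method is not available here, because uniformization on cubes fails in $W$ (Proposition \ref{nounif}). The codes will instead be recovered from the parameters which define the sections:

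\medskip
\noindent\textbf{Theorem \ref{descent}.} \textit{In $W$, let $c$ be an $L$-generic branch of a tame tree. Every $\borel$ set definable from $c$ and ordinals has a code in $L[c]$.}
\medskip

Parts (1) and (2) together show that the Ramsey property does not imply the Baire property, although the two exclude many of the same pathological sets \cite{HLZ}. Earlier separations of this kind are due to Shelah \cite{Sh85} and Laguzzi \cite{Laguzzi}.

The plan of obtaining homogeneity from a class of forcings with amalgamation is Shelah's \cite{Sh84}; it was used for mad families in \cite{HS}. The forcings here are Laver forcings with an ultrafilter at each node, which go back to \cite{Louveau} and \cite{JSQ} and are called ultralaver forcings in \cite{GKSW}.

Section \ref{basic} will review these forcings. Section \ref{jumps} will represent a selective ultrafilter of the extension by an ultrafilter of the ground model, called a jump. Section \ref{tame} will study the tame ultrafilters, which are generated from selective ones by sums and jumps. Section \ref{amalg} will show that they can be amalgamated, with one side approximated by functions of the common part. This is the notion of a coheir from model theory. Section \ref{model} will construct $W$ in the manner of Robinson's infinite forcing. Sections \ref{positive} and \ref{negative} will prove (1) and (2).

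\section{Basic Concepts}\label{basic}

Until Section \ref{model}, the ground model $V$ satisfies $\mathsf{ZFC}+\diamondsuit$.

The letters $p,q,r,u,w,\beta,\gamma$ denote ultrafilters on countable sets, possibly principal. The words ``most'' and ``constant'' are understood modulo the ultrafilter at hand, and sets outside it are discarded without comment. The image of $p$ under $f$ is $f_*p$, and
$$\lim\nolimits_q p_j = \{Y : \{j : Y \in p_j\} \in q\}.$$
The notation $p = \sum_q p_j$ means that $p = \lim_q p_j$ and the $p_j$ concentrate on pairwise disjoint sets. The index $j$ is then a function on the domain of $p$. A nonprincipal ultrafilter is \emph{selective} if every function is constant or injective on one of its members. Equivalently, it is both a P-point and a Q-point.

\begin{lemma}\label{fibres}
Suppose $f$ maps $\sum_q p_j$ to $\sum_r r_a$, and the index of $f(i)$ is a finite-to-one function $a(j)$ of the index $j$ of $i$. Then $f_*p_j = r_{a(j)}$ for most $j$.
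\end{lemma}

\begin{proof}
Otherwise, since the fibres are finite, there are sets $Y_a \in r_a$ of points of index $a$ with $Y_{a(j)} \notin f_*p_j$ for most $j$. Then $\bigcup_a Y_a$ belongs to the second sum, and its preimage does not belong to the first.
\end{proof}

\begin{definition}
A \emph{tree} is a countable rooted tree $T$ of height $\omega$ together with a nonprincipal ultrafilter $u_t$ on the immediate successors of each node $t$. The $u_t$ are its \emph{steps}. Write $T_t = \{s : s \geq t\}$. A set is \emph{large} if it belongs to every step. A \emph{neighborhood} of $t$ is a subtree $H$ of $T_t$ with root $t$ such that $H \in u_s$ for all $s \in H$. It is itself a tree.

$\bbL(T)$ is the set of all neighborhoods, ordered by inclusion. It is $\sigma$-centered and adds a branch $\dot b$. Write $t \pure \theta$, and say that $t$ \emph{purely forces} $\theta$, if some neighborhood of $t$ forces $\theta$.
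\end{definition}

A tree will often be replaced by a neighborhood of its root. The following is standard.

\begin{fact}\label{laver}
(1) Given a neighborhood $H_t$ of each $t$, there is a large set $A$ such that $s \in H_t$ whenever $t \leq s$ and $(t,s] \subseteq A$.

(2) Let $D \subseteq T$. Each node has a neighborhood which is disjoint from $D$ or all of whose branches meet $D$.

(3) A branch is generic if and only if it is almost contained in every large set of the ground model.

(4) Each node purely forces $\theta$ or $\neg\theta$. Moreover, $t \pure \theta$ if and only if $s \pure \theta$ for $u_t$-most $s$.

(5) Suppose $s \pure \theta_s$ for all $s$. Then it is forced that $\theta_s$ holds for almost all $s \in \dot b$, and each $t$ purely forces that $\theta_s$ holds for all $s \in \dot b \cap T_t$. In particular, a name $\dot Y$ for a subset of $\dot b$ is forced to be almost equal to $\dot b \cap \{s : s \pure s \in \dot Y\}$.
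\end{fact}

\begin{proof}
For (1), omit $s$ from $A$ if some $H_t$ contains the predecessor of $s$ but not $s$.

For (2), let $\bar D$ be the least superset of $D$ such that $\bar D \in u_t$ implies $t \in \bar D$. Nodes outside $\bar D$ satisfy the first alternative. Nodes in $\bar D$ satisfy the second, by induction on the generation of $\bar D$.

For the nontrivial direction of (3), let $D$ be the set of roots of the members of a dense set, and choose one such member for each $t \in D$. The second alternative of (2) holds at every node. Apply (1) to both families of neighborhoods.

The equivalence in (4) is immediate. It shows that the set $D$ of nodes purely deciding $\theta$ equals $\bar D$. As $D$ meets every neighborhood, $D = T$. Finally, (5) follows from (1) and (3).
\end{proof}

\begin{definition}
An ultrafilter $p$ on $T$ \emph{converges} to $t$, written $p \to t$, if it contains every neighborhood of $t$. It is \emph{short} if it contains a wellfounded subtree of $T$.

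If $\dot x$ names an element of a countable ground model set, let $\tp_t(\dot x) = \{Y : t \pure \dot x \in Y\}$. If $t \pure t \leq \dot k \in \dot b$, then $\tp_t(\dot k)$ is called a \emph{stopping ultrafilter} at $t$.
\end{definition}

By Fact \ref{laver}, every branch of some neighborhood of $t$ meets $\{k : k \pure \dot k = k\}$, and $\tp_t(\dot k)$ concentrates on the first such nodes. So a stopping ultrafilter is a wellfounded iterated sum of steps. It is short and converges to $t$.

\begin{lemma}\label{exact}
Let $p = \sum_q p_j$ and $\zeta_*p \to t$. Suppose $\tau$ is finite-to-one and $t \leq \tau(j) \leq \zeta(i)$ for most $i$, where $j$ is the index of $i$. Then $\tau_*q \to t$, and $\zeta_*p_j \to \tau(j)$ for most $j$.
\end{lemma}

\begin{proof}
The first claim is clear. If the second fails, choose neighborhoods $H_s$ of the nodes $s$ with $H_{\tau(j)} \notin \zeta_*p_j$ for most $j$. By Fact \ref{laver}(1), $t$ has a neighborhood $H$ such that $t \leq s \leq k \in H$ implies $k \in H_s$. Then $H \notin \zeta_*p$.
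\end{proof}

\begin{definition}
A map $\tau : M \to T$ between trees is \emph{regular} if it is finite-to-one, strictly increasing, and $\tau_*u_x \to \tau(x)$ for all $x$. It is a \emph{cover} at $t$ if, in addition, it sends the root to $t$ and immediate successors to immediate successors. In that case $\tau_*u_x = u_{\tau(x)}$.

A tree $S$ \emph{refines} a tree $M \subseteq S$ if they have the same root, every branch of $S$ meets $M$ infinitely often, and the step of $M$ at each $x$ is the stopping ultrafilter in $S$ of the next node of $M$.
\end{definition}

Under a regular map, the preimage of a neighborhood of $\tau(x)$ contains a neighborhood of $x$. By Fact \ref{laver}(3), the image of a generic branch is cofinal in a generic branch. Covers send neighborhoods to neighborhoods and, by K\"onig's lemma, wellfounded subtrees to wellfounded subtrees. If $S$ refines $M$, the two trees have the same generic extensions, and the same pure forcing and convergence at nodes of $M$.

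\section{Jumps}\label{jumps}

Let $\dot\CV$ be an $\bbL(T)$-name for a selective ultrafilter on $\dot b$. Define
$$w_t = \{Y \subseteq T : t \pure Y \cap \dot b \in \dot\CV\},$$
and let $w$ be this ultrafilter at the root. Then $w_t \to t$, and $w_t$ is not short. If $p \to t$, then $w_t = \lim_p w_s$. In particular, $w_t = \sum_\beta w_s$ for each stopping ultrafilter $\beta$ at $t$.

\begin{definition}
A function $f$ on $T$ is \emph{moving} if the root purely forces that $f$ is not constant modulo $\dot\CV$. An \emph{announcement} is a moving function $e : T \to T$ with $e(k) \leq k$ for all $k$.
\end{definition}

If $f$ is not moving, stop when its constant value is purely decided. This gives $w = \sum_\beta w_s$ with $f$ depending only on $s$. If $f : T \to \omega$ is moving, fix a numbering $\#$ of the nodes which starts at the root, and let $e_f(k)$ be the last $s \leq k$ with $\#s \leq f(k)$. Then $e_f$ is an announcement. If $e$ is an announcement, so is $e^-$, where $e^-(k)$ is the predecessor of $e(k)$, or the root if there is none.

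\begin{lemma}\label{announce}
If $e$ is an announcement, then $w = \sum_{e_*w} \beta_s$, where $\beta_s$ is a stopping ultrafilter at $s$ concentrating on $e^{-1}(s)$.
\end{lemma}

\begin{proof}
Let $\dot K$ name a member of $\dot\CV$ on which $e$ is injective. Let $\dot k_s$ name the element of $\dot K \cap e^{-1}(s)$, or $s$ if there is none, and let $\beta_s = \tp_s(\dot k_s)$. For $Z \subseteq T \times T$, Fact \ref{laver}(5) shows that $\{s \in b : (s,k_s) \in Z\}$ is almost equal to $\{s \in b : Z_s \in \beta_s\}$. So $\{k : (e(k),k) \in Z\} \in w$ if and only if $Z_s \in \beta_s$ for $e_*w$-most $s$.
\end{proof}

\begin{definition}
$\dot\CV$ is \emph{robust} if, for every cover $T'$ of $T$ at any node, $\bbL(T')$ forces that $\CV$, computed from the induced branch $b$, generates an ultrafilter on $b$. In this case $w$ is called a \emph{jump} of $T$.
\end{definition}

Robustness passes to neighborhoods and to images under announcements. It passes to refinements, since a cover of a refinement of $T$ refines a cover of $T$ above any node lying over $T$. It is also preserved when trees are joined below a new root.

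The next lemma is related to the polarized partition theorems of \cite{DLT}.

\begin{lemma}\label{existence}
Every tree has a robust name.
\end{lemma}

\begin{proof}
Say that a name $\dot k$ for a node \emph{enters} $\dot K$ at $s$ if $s \pure s \leq \dot k \in \dot K$. Names $\dot K_\alpha$, $\alpha < \omega_1$, for an almost decreasing sequence of infinite subsets of $\dot b$ will be constructed. There are $\aleph_1$ nice names for functions $T \to \omega$. At successor stages, make each in turn constant or injective.

At a limit $\alpha$, suppose that $\diamondsuit$ guesses a function $h$ on $T \times [\alpha]^{<\omega}$ such that $h(s,F)$ is a nice name entering $\dot b \cap \bigcap_{\xi \in F} \dot K_\xi$ at $s$. Write $\alpha$ as an increasing union of finite sets $F_n$, and let
$$\dot K_\alpha = \dot b \cap \{h(s,F_{|s|}) : s \in \dot b\}.$$
By Fact \ref{laver}(5), this is an infinite pseudo-intersection of the earlier sets. At other limits, take any pseudo-intersection. The sequence generates a selective ultrafilter $\dot\CV$. Let $\mathcal{K}$ be the set of nice names forced to belong to $\dot\CV$. The guessing ensures:

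$(*)$ Suppose each $\mathcal{A}_s$ is a set of nice names containing, for every $\dot K \in \mathcal{K}$, a name which enters $\dot K$ at $s$. Then there are $\dot k_s \in \mathcal{A}_s$ such that $\dot b \cap \{\dot k_s : s \in \dot b\}$ is forced to belong to $\dot\CV$.

Now let $\pi : T' \to T$ be a cover and let $\phi : T' \to 2$. By Fact \ref{laver}(5), it suffices to show that $\phi$ is forced to be constant on the part of the generic branch $b'$ lying over some member of $\CV$.

If $\dot k$ enters $\dot b$ at $s$, its \emph{pattern} at $s$ assigns to each $y \in \pi^{-1}(s)$ the color which $y$ purely forces for the node of $b'$ over $\dot k$. Let $\Sigma_s$ be the set of patterns which, for every $\dot K \in \mathcal{K}$, belong to some name entering $\dot K$ at $s$. There are finitely many patterns at $s$. So $\Sigma_s \neq \emptyset$, and there is $\dot K^s \in \mathcal{K}$ such that every name entering $\dot K^s$ at $s$ has its pattern in $\Sigma_s$.

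Let $\sigma \in \Sigma_s$. Mix the names $\dot K^a \cap T_a$, for the successors $a$ of $s$, according to which $a$ lies on $\dot b$. Take a name with pattern $\sigma$ which enters the mixture at $s$. For most $a$, its pattern $\sigma_a$ at $a$ belongs to $\Sigma_a$, and
$$\sigma(y) = \lim\nolimits_{y' \to u_y} \sigma_{\pi(y')}(y') \qquad (y \in \pi^{-1}(s)).$$
Recursion from the root therefore gives $\psi : T' \to 2$ such that $\psi \upharpoonright \pi^{-1}(s) \in \Sigma_s$ for all $s$, and $\psi(y) = \lim_{u_y} \psi$ for all $y$. The second property makes $\psi$ eventually constant on $b'$.

Apply $(*)$ with $\mathcal{A}_s$ the set of names with pattern $\psi \upharpoonright \pi^{-1}(s)$. For almost all $y \in b'$, the node of $b'$ over $k_{\pi(y)}$ has color $\psi(y)$. This is what was required.
\end{proof}

\begin{lemma}\label{lift}
Let $\dot\CV$ be robust and $\pi : T' \to T$ be a cover at $t$. The neighborhoods of the root of $T'$ and the sets $\pi^{-1}[Y]$, $Y \in w_t$, generate an ultrafilter. It is a jump of $T'$, called the \emph{lift} of $w_t$.
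\end{lemma}

\begin{proof}
Let $\CV'$ be the ultrafilter on $b'$ generated by $\CV$. By the chain condition, every countable subset of $\CV$ in $V[b']$ is covered by one in $V[b]$. So $\CV'$ is a P-point.

Let $\dot g$ name a function from $\omega$ to $\omega$. For $y \in T'$ of level $n$, choose a neighborhood $H_y$ and an antichain $F_y \subseteq H_y$, met by all its branches, such that the part of $H_y$ above each member of $F_y$ decides $\dot g(n)$. By K\"onig's lemma, only finitely many members of $F_y$ lie over $b$. Also $b'$ passes through $H_y$ for almost all $y \in b'$. Thus $g$ is dominated by a function in $V[b]$, and $\CV'$ is a Q-point. It is robust because covers compose. Its jump $w'$ converges to the root and projects to $w_t$.

Let $Y' \in w'$. By the chain condition and the P-point property, there is one $\bbL(T)$-name for a member of $\dot\CV$ whose copy on $b'$ is purely forced by the root to be almost contained in $Y'$. So there is $Y \in w_t$ such that the root purely forces $b'$ to meet $Z = \pi^{-1}[Y] \setminus Y'$ finitely. Stopping after the last such node gives a neighborhood $H$ with $H \cap Z$ contained in a wellfounded subtree. Remove the image of that subtree from $Y$, which is possible as $w_t$ is not short. Then $H \cap \pi^{-1}[Y] \subseteq Y'$.
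\end{proof}

\section{Tame Ultrafilters}\label{tame}

\begin{definition}
Principal ultrafilters have rank $0$. For $\alpha > 0$, an ultrafilter has rank at most $\alpha$ if it is isomorphic to one of the following:

(i) a selective ultrafilter;

(ii) a sum $\sum_q p_j$, where $q$ and all $p_j$ have rank less than $\alpha$;

(iii) a jump of an $\alpha$-tree. Here an \emph{$\alpha$-tree} is a tree whose steps have rank less than $\alpha$, and the term is used only when $\mathrm{cf}(\alpha) > \omega$.

An ultrafilter is \emph{tame} if it has a rank, and \emph{subtame} if it is an image of a tame ultrafilter. A tree is tame if its steps are.
\end{definition}

The stopping ultrafilters of an $\alpha$-tree have rank less than $\alpha$. A limit of subtame ultrafilters along a subtame ultrafilter is subtame.

A \emph{cut} of $p$ along $f$ is a decomposition $p = \sum_q p_j$ into tame ultrafilters such that $f$ is a finite-to-one function of $j$. Call $q$ the \emph{initial piece} and the $p_j$ the \emph{final pieces}. Two observations will be used.

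(C1) If $p = \sum_r r_i$ and $f$ depends only on $i$, then the initial piece of any cut along $f$ is an image of $r$. Indeed, $j$ takes finitely many values for each $i$.

(C2) If $p = \sum_r r_i$ with $r$ tame, and $f$ is nonconstant modulo each $r_i$, then cuts of the $r_i$ combine into a cut of $p$ with the same final pieces. Indeed, take the indices $i$ and the values of $f$ in $\omega$, and discard the finitely many pieces of $r_i$ on which $f \leq i$.

\begin{lemma}\label{cut}
If $p$ has rank at most $\alpha$, then it has a cut along any $f$ whose final pieces have rank at most $\alpha$ and whose initial piece has rank less than $\alpha + \omega_1$. If $p$ is a jump of an $\alpha$-tree and $f$ is moving, the final pieces can be taken of rank less than $\alpha$.
\end{lemma}

\begin{proof}
Use induction on $\alpha$. The principal and selective cases are clear.

Let $p = \sum_r r_i$, with terms of lower rank. If $f$ is nonconstant modulo most $r_i$, use (C2). Otherwise $f$ depends only on $i$. Cut $r = \sum_q r'_j$ along $f$, and let $p_j = \sum_{r'_j} r_i$.

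Let $p$ be a jump of an $\alpha$-tree $T$. If $f$ is not moving, then $p = \sum_\beta w_s$ with $f$ depending only on $s$. Cut $\beta = \sum_q \beta_j$ along $f$, and let $p_j = \sum_{\beta_j} w_s$. If $\beta_j$ is nonprincipal, then $p_j$ is a jump of the $\alpha$-tree formed by joining the trees $T_s$ below a new root with step $\beta_j$. Otherwise it is some $w_s$.

If $f$ is moving, Lemma \ref{announce} for $e_f$ gives $p = \sum_r \beta_s$, where $r$ is a jump of $T$ and $f \geq \#s$ on the piece $\beta_s$. If $f$ is constant modulo most $\beta_s$, this is a cut. Otherwise use (C2).
\end{proof}

\begin{definition}
A \emph{reading} of $T$ at $t$ is a pair $(p,\zeta)$ such that $p$ is tame and $\zeta_*p \to t$.
\end{definition}

\begin{lemma}\label{unfold}
(1) Let $(p,\zeta)$ be a reading at $t$ with $\zeta_*p$ not short. There are a tame cover $\pi : T' \to T$ at $t$ and readings $(p_y,\zeta)$ at $\pi(y)$, for $y \in T'$, such that $p_y = p$ at the root, $p_y = \sum_{u_y} p_{y'}$, and no $\zeta_*p_y$ is short. Consequently $\lim_q p_y = p$ whenever $q$ converges to the root.

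(2) Let $M$ be tame and $\tau : M \to T$ be regular, with every $\tau_*u_x$ short. After $M$ is replaced by a neighborhood of its root, $\tau$ extends to a cover defined on a tame refinement of $M$.
\end{lemma}

\begin{proof}
Given a reading at $t$ with $\zeta$ nonconstant, cut it along the successor of $t$ below $\zeta$. The initial piece maps finite-to-one onto $u_t$. By Lemma \ref{exact}, the final pieces are readings at the corresponding successors. If the original image is not short, then the images of most final pieces are not short, since the fibres are finite. Repeating this proves (1).

For (2), apply the same process to each $(u_x,\tau)$. It stays inside a wellfounded subtree of $T$. It ends at pieces on which $\tau$ is constant, and these are principal. Insert the resulting wellfounded tree between $x$ and its successors.
\end{proof}

The cover in (1) is called an \emph{unfolding} of the reading.

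Let $\dot c$ be an $\bbL(S)$-name for a generic branch of $T$. Say that $x \in S$ is \emph{based at} $t$ if $x$ purely forces $\dot c$ to pass through $H$, for each neighborhood $H$ of $t$.

\begin{lemma}\label{regular}
Let $S$ be an $\alpha$-tree and $\dot c$ be as above. Some neighborhood of the root has a refinement $\tilde S$, again an $\alpha$-tree, with the following properties. Some node of $\tilde S$ is based at a node of $T$. If $x_0$ is based at $t$, then some neighborhood of $x_0$ refines a tree $M$ with a regular map $\tau : M \to T$ such that $\tau(x_0) = t$ and $\tau$ induces $\dot c$.
\end{lemma}

\begin{proof}
Let $c_s = \{v : s \pure v \in \dot c\}$. Let $\tau(s)$ be the top of this chain if it is finite, and the root of $T$ otherwise. Some large set omits infinitely many nodes of each infinite $c_s$. Since $\dot c$ is generic, $c_s$ is finite for almost all $s$ on the generic branch of $S$, and the levels of $\tau(s)$ tend to infinity along it.

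Whenever $\tau$ is nonconstant modulo $u_s$, cut $u_s$ along $\tau$. Insert the indices $x$ of the cut as nodes between $s$ and its successors; if the final pieces are principal, use the successors themselves. Call these nodes marked, and let $\tau(x)$ be the value of $\tau$ on the piece $x$. Then $x \pure \tau(x) \in \dot c$. Discarding finitely many $x$ for each $s$ makes $\tau$ finite-to-one on the marked nodes. By Lemma \ref{cut}, the result $\tilde S$ is an $\alpha$-tree.

If $\tau$ is constant modulo $u_s$, its value belongs to $c_s$. Since the levels of $\tau$ tend to infinity, the generic branch has infinitely many marked nodes.

Call a marked $x$ bad if it is not based at $\tau(x)$. Choose neighborhoods $H_v$ so that each bad $x$ purely forces $\dot c$ not to pass through $H_{\tau(x)}$. A generic $c$ passes through $H_v$ for almost all $v \in c$. So only finitely many bad nodes lie on the generic branch.

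Given $x_0$, set $\tau(x_0) = t$, and let $M$ consist of $x_0$ and the marked nodes above it which are not bad. By Fact \ref{laver}, pass to a neighborhood of $x_0$ in which every branch meets $M$ infinitely often and which forces $\tau[\dot b \cap M] \subseteq \dot c$. Let $x \in M$ and let $H$ be a neighborhood of $\tau(x)$. Most successors $x'$ of $x$ in $M$ purely force $\dot c$ to pass through $H$ and to contain $\tau(x')$. As $\tau$ is finite-to-one, $\tau(x) < \tau(x') \in H$ for most $x'$. So $\tau$ is regular on a neighborhood of $x_0$.
\end{proof}

\begin{lemma}\label{forms}
A reading $(p,\zeta)$ at $t$ of rank $\alpha > 0$ has one of the following forms.

(I) $p = \sum_q p_i$ with $q$ of lower rank, and there is a function $\tau$ of $i$ with $t \leq \tau \leq \zeta$. Either $\zeta = \tau$, or $p$ has a cut along $\sigma$ with final pieces of lower rank, where $\sigma$ is the successor of $\tau$ below $\zeta$.

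(II) $p$ is the jump for a robust name $\dot{\mathcal{U}}$ of an $\alpha$-tree $S$ which refines a tree $M$. There is a regular $\tau : M \to T$ sending the root to $t$. It is forced that, for each $x \in \dot b \cap M$, $\zeta(k) \geq \tau(x)$ for $\dot{\mathcal{U}}$-most $k$.
\end{lemma}

\begin{proof}
A selective $p$ has form (I), with $q$ principal and $\tau = t$.

Let $p = \sum_q p_i$, with terms of lower rank, and let $c_i = \{v : T_v \in \zeta_*p_i\}$. Some large set omits infinitely many nodes of each infinite $c_i$. Since $\zeta_*p \to t$, most $c_i$ are finite. Let $\tau(i)$ be the top of $c_i$. If $\zeta \neq \tau$, then $\sigma$ is nonconstant modulo most $p_i$, and (C2) gives (I).

Let $p$ be a jump of an $\alpha$-tree $S$. Let $\dot c$ name the set of $v$ such that $\zeta(k) \geq v$ for $\dot{\mathcal{U}}$-most $k$. Suppose the root purely forces $\dot c$ to be finite. Stopping gives $p = \sum_\beta w_s$, where $s$ purely decides the top $\tau(s)$ of $\dot c$. Either $\zeta = \tau$, or $\sigma$ is moving on $S_s$ for most $s$. Lemma \ref{cut} and (C2) give (I).

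Otherwise assume $\dot c$ is forced to be infinite. For each neighborhood of $t$, the root purely forces $\dot c$ to pass through it. For each $s \in S$ choose, if possible, a large $A_s \subseteq T$ with $s \pure \dot c \not\subseteq^* A_s$. There is one large $A$ contained in each $A_s$ from some level on. A neighborhood of the root which forces $\dot c \subseteq^* A$ contains no such $s$, so it forces $\dot c$ to be generic. The root is based at $t$, and Lemma \ref{regular} gives (II).
\end{proof}

In form (II), let $d(k)$ be the last $x \in M$ with $x \leq k$ and $\tau(x) \leq \zeta(k)$. This is an announcement. So
\begin{equation}\label{split}
p = \sum\nolimits_{d_*p} \beta_x, \qquad \tau(x) \leq \zeta \text{ on the piece } \beta_x,
\end{equation}
where $d_*p$ is a jump of $S$ concentrating on $M$, and each $\beta_x$ has lower rank.

\begin{lemma}\label{generate}
A class $\CC$ of readings of $T$ contains all readings if it has the following properties.

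(a) It contains the readings whose image is principal or is a step.

(b) If $(p,\zeta \circ g) \in \CC$ and $g_*p$ is tame, then $(g_*p,\zeta) \in \CC$.

(c) In the situation of Lemma \ref{exact}, if $(q,\tau)$ and most $(p_j,\zeta)$ belong to $\CC$, then so does $(p,\zeta)$.

(d) Let a tame $S$ refine $M$, let $\tau : M \to T$ be regular, and let $w$ be a jump of $S$ concentrating on $M$. If $(u_x,\tau) \in \CC$ for all steps $u_x$ of $M$, then $(w,\tau) \in \CC$.
\end{lemma}

\begin{proof}
Use induction on the rank. Form (II) is handled by (\ref{split}), (d), and (c).

In form (I), $(q,\tau) \in \CC$. By (C1) and (b), so is the initial piece of any cut of $p$ along $\tau$. If $\zeta = \tau$, use (a) and (c). Otherwise let $p = \sum_r p'_l$ be the given cut along $\sigma$, and cut $r = \sum_{q'} r_j$ along $\tau$. Then $(q',\tau) \in \CC$, and $\sigma_*r_j = u_{\tau(j)}$ by Lemma \ref{exact}. Hence $(r,\sigma) \in \CC$. The $p'_l$ have lower rank, so (c) applies once more.
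\end{proof}

\begin{lemma}\label{sublift}
Let $S$, $M$, and $w$ be as in (d). Let $\pi : M' \to M$ be a cover at the root with subtame steps. The neighborhoods of the root of $M'$ and the preimages of the members of $w$ generate a subtame ultrafilter.
\end{lemma}

\begin{proof}
By Lemma \ref{cut}, a subtame ultrafilter is a finite-to-one image of a tame one. So $M'$ has a tame cover $M''$. By Lemma \ref{unfold}(2), the map $M'' \to M \subseteq S$ extends to a cover of $S$ by a tame refinement of $M''$, in which the nodes over $M$ are those of $M''$. Lift $w$ to this cover by Lemma \ref{lift}, and project the lift to $M'$. Neighborhoods project to neighborhoods, so the result is generated as claimed.
\end{proof}

\section{Amalgamation of Tame Ultrafilters}\label{amalg}

\begin{definition}
Let $f_*p = r$, with $r$ tame. A \emph{section} is a function $s$ such that $f(s(a)) = a$ for $r$-most $a$. If $\FU$ is an ultrafilter on the set of sections and $g_*p' = r$, let $p' \ltimes \FU$ consist of the sets $Y$ such that
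$$\text{for $\FU$-most $s$, for $p'$-most $i$, } \quad (i,s(g(i))) \in Y.$$
$\FU$ is a \emph{scheme} for $p$ over $r$ if, whenever $p'$ is tame and $g_*p' = r$, the ultrafilter $p' \ltimes \FU$ is subtame and has second marginal $p$. The ultrafilter $r$ is a \emph{base} if every tame $p$, with any map onto $r$, has a scheme.
\end{definition}

So $p' \ltimes \FU$ amalgamates $p'$ and $p$ over $r$. Schemes pass to images of $p$ over $r$. A principal $r$ is a base: take $\FU = p$.

Given a family of ultrafilters $\FU_j$, a \emph{box} is a set $\prod_j A_j$ with $A_j \in \FU_j$. An intersection of boxes is a box if each coordinate is restricted only finitely often. This is the reason for insisting on finite fibres.

\begin{lemma}\label{sums}
Let $r = \sum_{r'} r_a$, where $r'$ is tame and the $r_a$ are bases. Let $p$ be tame and $f_*p = r$. Suppose $p = \sum_{q^*} p^*_l$, the index $a$ of $f$ depends only on $l$, and $q^*$ has a scheme over $r'$. Then $p$ has a scheme over $r$. In particular, a sum of bases along a base is a base.
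\end{lemma}

\begin{proof}
Cut $p = \sum_q p_j$ along $a$. By (C1), $q$ has a scheme $\FU'$ over $r'$. By Lemma \ref{fibres}, $p_j$ maps to $r_{a(j)}$, so it has a scheme $\FU_j$. A section $s'$ for $q$ and sections $s_j$ for the $p_j$ combine to the section which is $s_{s'(a)}$ on the piece $r_a$. Let $\FU$ be an ultrafilter extending the image of the product of $\FU'$ and the filter of boxes.

Let $p'$ be tame and map to $r$. Cut $p' = \sum_{q'} p'_i$ along $a$. Then
$$p' \ltimes \FU = \lim\nolimits_{(i,j) \to q' \ltimes \FU'} \ p'_i \ltimes \FU_j.$$
Indeed, let $Y$ belong to the right side, and let $Z = \{(i,j) : Y \in p'_i \ltimes \FU_j\}$. Each $j$ occurs in finitely many such pairs. So there is a box on which $s_j$ witnesses $Y \in p'_i \ltimes \FU_j$ for all $(i,j) \in Z$. Also $\FU'$-most $s'$ witness $Z \in q' \ltimes \FU'$. Together these witness $Y \in p' \ltimes \FU$. The right side is subtame with second marginal $p$.
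\end{proof}

\begin{lemma}\label{selective}
Every selective ultrafilter $r$ is a base.
\end{lemma}

\begin{proof}
Let $f_*p = r$, and use induction on the rank of $p$. If $p$ is selective, $f$ is an isomorphism. Otherwise $p = \sum_q p_j$, with $q$ tame, in one of two ways: $q$ has lower rank and $f$ depends only on $j$; or the $p_j$ have lower rank and $f$ is nonconstant modulo each of them. This is clear for sums, and for jumps when $f$ is not moving. When $f$ is moving, apply Lemma \ref{announce} to $e_f^-$. On the piece $\beta_s$, $f$ bounds the number of a successor of $s$ distributed according to $u_s$, so it is nonconstant.

In the first case, use Lemma \ref{sums} with principal $r_a$. In the second, $r = \lim_q f_*p_j$ is a limit of countably many nonprincipal ultrafilters. As $r$ is a P-point, $f_*p_j = r$ for most $j$. If $\FU_j$ is a scheme for $p_j$, then $\lim_q \FU_j$ is a scheme for $p$.
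\end{proof}

For the next three lemmas, fix a tame tree $T$ whose steps are bases. Its stopping ultrafilters are bases by Lemma \ref{sums}. Two ways of combining a reading with a cover will be needed. The first approximates the cover, and the second approximates the reading.

Let $\pi : T' \to T$ be a tame cover, and fix schemes $\FU_y$ for $u_y$ over $u_{\pi(y)}$. A family of sections $(s_y : y \in T')$ determines maps $\sigma_y$, each defined on a neighborhood of $\pi(y)$. Namely, $\sigma_y(\pi(y)) = y$, and $\sigma_y(v') = s_{\sigma_y(v)}(v')$ when $v'$ is a successor of $v$.

\begin{lemma}\label{first}
For every reading $(p,\zeta)$ at $\pi(y)$, there is a subtame ultrafilter $p^y$ such that for each $Y \in p^y$ there is a box on which $(i,\sigma_y(\zeta(i))) \in Y$ for $p$-most $i$. The first marginal of $p^y$ is $p$, and the second converges to $y$.
\end{lemma}

\begin{proof}
For a neighborhood $H$ of $y$, there is a box on which $\sigma_y^{-1}[H]$ contains a neighborhood of $\pi(y)$. So the second sentence follows from the first. The first is proved by Lemma \ref{generate}, for all $y$ at once. Properties (a) and (b) are immediate.

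For (c), let $p^y = \lim_{(j,y') \to q^y} p_j^{y'}$. The box needed for $p_j^{y'}$ restricts only coordinates in $T'_{y'}$. So each coordinate is restricted by finitely many pairs $(j,y')$, and all the required boxes can be intersected.

For (d), the pairs $(x,y')$ with $y' \geq y$ and $\tau(x) = \pi(y')$ form a cover $M'$ of $M$, with steps $u_x^{y'}$. Let $w^y$ be the ultrafilter of Lemma \ref{sublift}. Given a neighborhood $H'$ of the root of $M'$, intersect the boxes which witness $H' \in u_x^{y'}$ for $(x,y') \in H'$. On the resulting box, $\{x : (x,\sigma_y(\tau(x))) \in H'\}$ contains a neighborhood of the root, and so belongs to $w$. Since $w^y$ is generated by such $H'$ and the preimages of members of $w$, it is as required.
\end{proof}

Let $(p,\zeta)$ be a reading at $t$. An $\bbL(T)$-name $\dot a$ for a point of the domain of $p$ is \emph{admissible} if $t \pure t \leq \zeta(\dot a) \in \dot b$. If $T'$ is a cover and $y \in T'$ lies over $t$, let $\tp^+_y(\dot a) = \tp_y(\dot y,\dot a)$, where $\dot y$ names the node of the generic branch of $T'$ over $\zeta(\dot a)$.

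\begin{lemma}\label{second}
For every reading $(p,\zeta)$ at $t$, there is an ultrafilter $\FN$ on the admissible names such that, for every tame cover and every node $y$ over $t$, the ultrafilter $p[y] = \lim_\FN \tp_y^+(\dot a)$ is subtame with second marginal $p$.
\end{lemma}

\begin{proof}
Use Lemma \ref{generate}. Property (a) follows from the definition of a scheme, and (b) is immediate.

For (c), admissible names $\dot e$ for $q$ and $\dot a_j$ for the $p_j$ combine to the name $\dot a_{\dot e}$. Take any ultrafilter extending the image of the product of the ultrafilter for $q$ and the filter of boxes. Then
$$p[y] = \lim\nolimits_{(y',j) \to q[y]} p_j[y'].$$
To see this, let $Y$ belong to the right side, and let $Z = \{(y',j) : Y \in p_j[y']\}$. On a box, $Y \in \tp^+_{y'}(\dot a_j)$ for all $(y',j) \in Z$. If also $Z \in \tp^+_y(\dot e)$, then $Y \in \tp^+_y(\dot a_{\dot e})$ by Fact \ref{laver}(5), since each $y'$ occurs in finitely many pairs.

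For (d), admissible names $\dot a_x$ for the steps of $M$ determine names $\dot x_n$, where $\dot x_0$ is the root and $\dot x_{n+1} = \dot a_{\dot x_n}$. For $Y \in w$, let $\dot a^Y$ name the first $\dot x_n$ in $Y$, or the root if there is none. Define $\FN$ as an iterated limit of these names. The outer limit is along an ultrafilter on $w$ containing $\{Y : Y \subseteq Y_0\}$ for each $Y_0 \in w$. The inner limit is along an ultrafilter containing the boxes.

Given a tame cover and $y$, the pairs $(y',x)$ with $y' \geq y$ over $\tau(x)$ form a cover $M'$ of $M$, with steps $u_x[y']$. Let $H'$ be a neighborhood of its root and $Y \in w$. By Fact \ref{laver}(2), shrink $H'$ so that the projection of each of its branches meets $Y$. On a box, $H' \in \tp^+_{y'}(\dot a_x)$ for all $(y',x) \in H'$. Then $y$ purely forces that the pairs corresponding to the $\dot x_n$ form a branch of $H'$. So $\tp_y^+(\dot a^Y)$ contains $H'$ and the preimage of $Y$. Hence $w[y]$ is the ultrafilter of Lemma \ref{sublift}.
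\end{proof}

\begin{lemma}\label{jumpbase}
Every jump of $T$ is a base.
\end{lemma}

\begin{proof}
Let $\zeta_*p = w$. A scheme is found by induction on the rank of $p$, simultaneously for all jumps $w$ of all neighborhoods in $T$. Let $t$ be the root of the neighborhood. Four claims come first.

\emph{Claim 1.} Let $p = \sum_q p_j$ and $\tau$ be as in Lemma \ref{exact}. Then the decomposition is \emph{early}, meaning $\zeta_*p_j = w_{\tau(j)}$ for most $j$, or \emph{late}, meaning $e \circ \zeta \leq \tau$ for some announcement $e$.

If it is not early, choose $Y_s \in w_s$ with $Y_{\tau(j)} \notin \zeta_*p_j$ for most $j$. Let $e(k)$ be the first $s \in [t,k]$ with $k \notin Y_s$, or $k$ if there is none. Then $e \circ \zeta \leq \tau$. By Fact \ref{laver}(5), $t$ purely forces $Y_s \cap \dot b \in \dot\CV$ for all $s \in \dot b$. So $e$ is moving.

\emph{Claim 2.} Suppose $p = \sum_q p_j$, $e$ is an announcement, $e \circ \zeta$ depends only on $j$, and $q$ has a scheme over $e_*w$. Then $p$ has a scheme.

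This follows from Lemmas \ref{announce} and \ref{sums}. Note that $e \circ \zeta \leq \tau(j)$ makes $e \circ \zeta$ depend only on $j$.

\emph{Claim 3.} If the decomposition is early, $q$ is tame, and the $p_j$ have schemes $\FU_j$, then $p$ has a scheme.

Take $\FN$ for $(q,\tau)$ from Lemma \ref{second}. An admissible name $\dot a$ and sections $s_j$ combine to the section $s(v) = s_{j(v)}(v)$, where $j(v)$ is the value of $\dot a$ purely forced by $v$. Let $\FU$ extend the image of the product of $\FN$ and the filter of boxes.

Let $p'$ be tame with $g_*p' = w$, and unfold $(p',g)$ to a cover $\pi$ with root $y_0$. By Lemma \ref{fibres}, one may assume $g_*p'_y = w_{\pi(y)}$ for all $y$. It suffices to show
$$p' \ltimes \FU = \lim\nolimits_{(y,j) \to q[y_0]} \ p'_y \ltimes \FU_j.$$
Let $Y$ belong to the right side, and let $Z = \{(y,j) : Y \in p'_y \ltimes \FU_j\}$. Take $(s_j)$ in a box witnessing all these memberships, and take $\dot a$ with $Z \in \tp^+_{y_0}(\dot a)$. Let $\beta$ be the stopping ultrafilter of the node over $\tau(\dot a)$. As $\tau$ is finite-to-one, $\beta$-most $y$ purely force $\dot a = j$ for some $j$ with $(y,j) \in Z$. Then $j(v) = j$ on a neighborhood of $\pi(y)$. So $(i,s(g(i))) \in Y$ for $p'_y$-most $i$. Since $p' = \lim_\beta p'_y$, the claim follows.

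\emph{Claim 4.} The lift of $w$ to a tame cover has a scheme.

Use the sections $\sigma_y$ of Lemma \ref{first}, where $y$ is the root, and an ultrafilter containing the boxes. Then $p' \ltimes \FU = (p')^y$. Its second marginal converges to $y$ and projects to $w$, so it is the lift.

Now apply Lemma \ref{forms}. Consider form (I). If $\zeta = \tau$, use Claim 2 with $e$ the identity. Otherwise apply Claim 1 to the cut along $\sigma$. If it is early, use Claim 3. If it is late, then $e^- \circ \zeta \leq \tau$, and Claim 2 applies to $q$.

Consider form (II). Call $x \in M$ \emph{long} if $\tau_*u_x$ is not short.

Suppose the root purely forces that infinitely many long nodes lie on the branch. Send $k$ to the last long $x$ which has a successor $x^+ \leq k$ in $M$ with $\tau(x^+) \leq \zeta(k)$. This is an announcement for $\dot{\mathcal{U}}$, so it gives $p = \sum_q \beta_x$ with the $\beta_x$ of lower rank. If this decomposition were late, then $e \circ \zeta$ would be constant modulo most $\beta_x$. By Lemma \ref{announce}, there are wellfounded subtrees $Z_v$ with $k \in Z_{e(k)}$ for $w$-most $k$. So $\zeta_*\beta_x$ would be short. But $x^+$ is distributed according to $u_x$ and $\tau(x^+) \leq \zeta$, so $x$ would not be long. Hence the decomposition is early, and Claim 3 applies.

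Otherwise, stop at a node $x \in M$ having a neighborhood without long nodes. This decomposes $p$ along a stopping ultrafilter, which has lower rank. If the decomposition is late, Claim 2 applies. If it is early, Claim 3 reduces the problem to the jumps at these nodes $x$. So assume there are no long nodes. By Lemma \ref{unfold}(2), $\tau$ extends to a tame cover $T'$ of $T$ which refines $M$.

Consider (\ref{split}), and let $q = d_*p$. If it is early, Claim 3 applies. If it is late, let $y(x)$ be the node of $T'$ below $x$ and over the value of $e \circ \zeta$. Then $y_*q$ converges to the root and projects to $e_*w$. So it is the lift of $e_*w$, and it has a scheme by Claim 4.

The ultrafilter $q$ comes from a name for a selective ultrafilter on the generic branch of $M$, and hence of $T'$. The function $y$ is moving for this name, since otherwise $y_*q$ would be short. By Lemma \ref{announce}, $q$ is a sum along $y_*q$, and therefore so is $p$. Claim 2 completes the proof.
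\end{proof}

Induction on the rank, using Lemmas \ref{sums}, \ref{selective}, and \ref{jumpbase}, now gives:

\begin{theorem}\label{allbases}
Every tame ultrafilter is a base.
\end{theorem}

\section{The Model}\label{model}

Assume $V = L$ from now on. Take trees to have their nodes in $\omega$, so that branches are reals. For each tame tree, fix a robust name and its ultrafilters $w_t$.

\begin{definition}
An \emph{arrow} $S \to T$ between tame trees is a nice $\bbL(S)$-name for an $L$-generic branch of $T$. Arrows compose. Regular maps and inclusions of neighborhoods give arrows.

If $\tau : M \to T$ is regular, a \emph{state} over $v \in T$ is a tame ultrafilter $\rho$ on $M$ such that $\tau_*\rho$ converges to $v$ and is not short.
\end{definition}

By Lemma \ref{regular}, for every arrow $S \to T$ there is an arrow $M \to S$ such that the composite is given by a regular map. The ultrafilter $w_x$ of $M$ is a state over $\tau(x)$. Unfolding it gives states over all nodes of a neighborhood of $\tau(x)$.

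\begin{lemma}\label{square}
Suppose regular maps $\tau_1 : M_1 \to T$ and $\tau_2 : M_2 \to T$ of tame trees have states over a common node. Then there are a tame $S$ and arrows $S \to M_1$ and $S \to M_2$ which induce the same branch of $T$.
\end{lemma}

\begin{proof}
Each node of $S$ will carry a node $v \in T$ and states $\rho^1$, $\rho^2$ over $v$. At an even level, unfold $\rho^2$. Lemma \ref{first}, applied to $(\rho^1,\tau_1)$ and this cover, gives a subtame ultrafilter on pairs $(x,y)$ with $y$ over $\tau_1(x)$. Use a tame preimage of it as the step. A successor corresponding to $(x,y)$ carries $\tau_1(x)$ and the states $w_x$ and $\rho^2_y$. At odd levels, exchange the two sides.

Let $x_n$ be the node of $M_1$ chosen at step $2n$. The limit of $\rho^1$ along an odd step is its previous value, by Lemma \ref{unfold}(1). So the type of $x_{n+1}$, at the node where $x_n$ has just been chosen, is $w_{x_n}$, which converges to $x_n$. By Fact \ref{laver}(5), the $x_n$ eventually increase, and $(x_n,x_{n+1}]$ is eventually contained in any given large set. So they determine a generic branch of $M_1$. The same holds for $M_2$. The images of both sequences are subsequences of the increasing sequence of nodes $v$.
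\end{proof}

\begin{definition}
For a tame $T$, let $\bbQ_T$ consist of the finite sequences of arrows $T = T_0 \leftarrow T_1 \leftarrow \dots \leftarrow T_n$, ordered by end extension. A generic filter gives an infinite sequence. Let $b_n$ be the set of nodes of $T_n$ which some $\bbL(T_m)$, $m \geq n$, forces to lie on the induced branch.

Since inclusions of neighborhoods can always be appended, $b_n$ is $L$-generic and is induced by $b_{n+1}$. Let $R = \bigcup_n \mathbb{R}^{L[b_n]}$ and $W = L(R)$. Write $T \Vvdash \varphi$ if $\bbQ_T$ forces $W \models \varphi$. Here $\varphi$ may mention $R$, constructible parameters, and $\bbL(T)$-names for reals.
\end{definition}

The initial tree is immaterial. Below a sequence ending in $S$, the forcing $\bbQ_T$ is a copy of $\bbQ_S$ giving the same $R$. So $\Vvdash$ pulls back along arrows, and every statement is decided after pulling back along some arrow.

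\begin{lemma}\label{truth}
For each $\varphi$, the conditions $H \in \bbL(T)$ with $H \Vvdash \varphi(\dot b)$ or $H \Vvdash \neg\varphi(\dot b)$ are dense. If $c \in R$ is any $L$-generic branch of any tame tree, then $W \models \varphi(c)$ if and only if $c$ passes through some $H$ with $H \Vvdash \varphi(\dot b)$.
\end{lemma}

\begin{proof}
Work below a given condition. There is a regular map $M_1 \to T$ such that $M_1$ decides $\varphi$, say positively. Let $H$ be a neighborhood over all of whose nodes $M_1$ has states. If $H \Vvdash \varphi$ fails, there is a regular $M_2 \to H$ with $M_2 \Vvdash \neg\varphi$. Lemma \ref{square} gives a contradiction.

Now $c$ passes through some $H$ which decides $\varphi$. By genericity, some $\bbL(T_m)$ forces that a name for $c$ is a generic branch of $H$. This is an arrow $T_m \to H$, so the decision of $H$ is true in $W$.
\end{proof}

Every set in $W$ is definable there from $R$, ordinals, and some $b_n$. By Lemma \ref{truth}, a real so defined belongs to $L[b_n]$. Hence $\mathbb{R}^W = R$ and $\omega_1^W = \omega_1^L$.

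\begin{proposition}
$W \models \mathsf{DC}$.
\end{proposition}

\begin{proof}
Since $W = L(\mathbb{R})^W$, it suffices to treat a total relation $P$ on the reals. Suppose $T \Vvdash$ ``$P$ is total'', and let $\dot y_0$ name a real. By density, it is enough to find an arrow $S \to T$ such that $S \Vvdash$ ``there is an infinite $P$-chain starting at $\dot y_0$''.

A node $z \in S$ of level $n$ will carry arrows $T = T_0 \leftarrow \dots \leftarrow T_n$ and $\bbL(T_k)$-names $\dot y_k$ with $T_{k+1} \Vvdash P(\dot y_k,\dot y_{k+1})$. Write $T^z$ for $T_n$. Let $O$ be the set of $v \in T^z$ for which these data can be extended by one term, with the root of $T_{n+1}$ based at $v$.

Every condition of $\bbL(T^z)$ has an extension contained in $O$. Indeed, there is a regular map into that condition from a tree $M$ with a name for a $P$-successor of $\dot y_n$. If $\rho$ is a state over $v$, join the trees $M_x$ below a new root with step $\rho$. This root is based at $v$. It follows that $O$ belongs to the jump of $T^z$. Let the successors of $z$ be the members of $O$, with this jump as the step, each carrying a corresponding extension.

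For a sentence $\theta$ in the forcing language of $T^z$, say that $z' \geq z$ \emph{affirms} $\theta$ if the root of $T^{z'}$ purely forces it of the induced branch. The jump converges to the root. So $z'$ affirms $\theta$ if and only if most of its successors do. Also, given a maximal antichain of $\bbL(T^z)$, most successors of $z'$ affirm that the branch passes through a particular member, because almost all nodes on a generic branch of $T^{z'}$ purely force this.

By Fact \ref{laver}(5), for each $z$ on a generic branch of $S$, the sentences which are eventually affirmed describe a generic branch of $T^z$. These branches are induced by one another. The first gives the arrow $S \to T$. By Lemma \ref{truth}, the values of the $\dot y_n$ form a $P$-chain.
\end{proof}

\section{Positive Answer for the Ramsey Ideal}\label{positive}

\begin{definition}
For a tame $T$, let $T^+$ be the tame tree of finite increasing sequences $(t_0,\dots,t_n)$ in $T$ which start at the root, with step $w_{t_n}$. The last entry gives a regular map $T^+ \to T$. A branch of $T^+$ is identified with the set of its entries other than the root.
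\end{definition}

\begin{lemma}\label{heredity}
Let $g$ be a generic branch of $T^+$ passing through a condition $K$, and let $c$ be the induced branch of $T$. Then $g$ is almost contained in each member of the ultrafilter $\CV$ of $L[c]$. Every infinite subset of $g$ is a generic branch. Those which contain a sufficiently long initial segment of $g$ pass through $K$.
\end{lemma}

\begin{proof}
A member of $\CV$ has the form $Y \cap c$, where $Y \in w_t$ for almost all $t \in c$. This gives the first claim.

Let $A \subseteq T^+$ be large. Choose $Y_t \in w_t$ so that appending a member of $Y_t$ to any sequence ending in $t$ gives a member of $A$. Intersecting with a neighborhood of $t$, arrange that $Y_t \in w_s$ for all $s \in Y_t$. Then
$$Z_s = Y_s \cap \bigcap\{Y_t : t < s \text{ and } s \in Y_t\} \in w_s.$$
There is $n_0$ such that the entries of $g$ satisfy $t_{n+1} \in Z_{t_n}$ for $n \geq n_0$. By induction, $t_m \in Y_{t_n}$ whenever $m > n \geq n_0$. The remaining claims follow from Fact \ref{laver}(1) and (3).
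\end{proof}

\begin{fact}[Mathias \cite{Mathias}]\label{mathias}
If $\CV$ is a selective ultrafilter and $Z$ is an $\analytic$ or $\coanalytic$ family of infinite subsets of its domain, then there is $X \in \CV$ with $[X]^\omega \subseteq Z$ or $[X]^\omega \cap Z = \emptyset$.
\end{fact}

\begin{theorem}\label{descent}
In $W$, let $c$ be an $L$-generic branch of a tame tree. Every $\borel$ set definable from $c$ and ordinals has a code in $L[c]$.
\end{theorem}

\begin{proof}
Let $\varphi(c,d)$ say that $d$ is a Borel code for the set defined from $c$. Write $d \approx d'$ if $d$ and $d'$ are Borel codes for the same set. This relation is $\Pi_1^1$.

If the theorem fails, Lemma \ref{truth} gives a tame $T$, with generic branch $\dot c$, such that $T \Vvdash$ ``there is a code, but none in $L[\dot c]$''. There are a regular $\tau : M \to T$ and an $\bbL(M)$-name $\dot d$ with $M \Vvdash \varphi(\dot c,\dot d)$. One may assume that $\tau$ preserves the root. The code will be moved down in three stages.

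\emph{Stage 1: to a cover of $T^+$.} A tame cover $\pi : C \to T^+$ is constructed in which each node $z$ carries a state $\rho_z$ over the last entry $t$ of $\pi(z)$. For $x \in M$, unfold the state $w_x$ to a cover of $T$ at $\tau(x)$, and let $w'_x$ be the lift of $w_{\tau(x)}$ to it. The successors of $z$ are pairs $(x,y)$, with step $\sum_{\rho_z} w'_x$. Such a pair carries the state at $y$, and its new entry in $T^+$ is the image of $y$ in $T$. This map is finite-to-one and sends the step to $\lim_{\rho_z} w_{\tau(x)} = w_t$.

Refine each step by inserting a node for $x$. At that node, the next $x$ has type $w_x$. As in Lemma \ref{square}, this gives an arrow $C \to M$ inducing the same branch $c$. So there is a $\borel$ function $D$, coded in $L$, with $C \Vvdash \varphi(\dot c,D(\dot b))$.

\emph{Stage 2: to $T^+$.} By Theorem \ref{allbases}, fix schemes $\FU_{z'}$ for $u_{z'}$ over $u_{\pi(z')}$. The pairs $(z,z')$ with $\pi(z) = \pi(z')$ form a tree $C^2$ with subtame steps $u_z \ltimes \FU_{z'}$. Let $S$ be a tame cover of $C^2$. Its two arrows to $C$ give branches $b$ and $b'$ which induce the same $c$. By absoluteness, $\bbL(S)$ forces $D(b) \approx D(b')$.

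Let $N$ be a countable elementary substructure of a large $H_\Theta$ containing these objects. Some large subset of $S$ is contained in each large set of $N$ from some level on. By Fact \ref{laver}(3), it gives a neighborhood of the root all of whose branches, in any extension, are $N$-generic. Let $H$ be its image in $C^2$. By K\"onig's lemma and $\Pi_1^1$ absoluteness, \emph{every} branch $(b,b')$ of $H$ satisfies $D(b) \approx D(b')$.

Define a section $\sigma$ of $\pi$ on a neighborhood of the root of $T^+$ by recursion. Suppose $z' = \sigma(a)$ has been defined. There are finitely many $z$ with $(z,z') \in H$. So there is one section $s$ such that, for each of them, $(z_1,s(\pi(z_1))) \in H$ for $u_z$-most $z_1$. Use $s$ to define $\sigma$ on most successors of $a$.

Now $\{z : (z,\sigma(\pi(z))) \in H\}$ contains a neighborhood of the root of $C$. This neighborhood forces $D(b) \approx D(\sigma[g])$, where $g$ is the induced branch of $T^+$. By Lemma \ref{truth}, some $K \in \bbL(T^+)$ satisfies $K \Vvdash \varphi(\dot c,D(\sigma[\dot g]))$.

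\emph{Stage 3: to $T$.} Work in a model $W$ obtained from $\bbQ_K$, with branches $g$ and $c$. By Lemmas \ref{heredity} and \ref{truth}, there is an initial segment $a$ of $g$ such that $D'(x) = D(\sigma[a \cup x])$ satisfies $\varphi(c,D'(x))$ for every infinite $x \subseteq g$. Give $D'$ a default value where this is undefined. The set
$$Z = \{x \in [c]^\omega : D'(x') \approx D'(x) \text{ for all } x' \in [x]^\omega\}$$
is $\coanalytic$, is coded in $L[c]$, and contains $[g]^\omega$. Apply Fact \ref{mathias} in $L[c]$ to obtain $X \in \CV$. By Shoenfield absoluteness, the same alternative holds in $W$. Since $g \cap X$ is infinite, it is the first. Thus $D'(X) \approx D'(g \cap X)$, and $D'(X)$ is a code in $L[c]$. This is a contradiction.
\end{proof}

\begin{theorem}\label{cube}
In $W$, if $A \subseteq [\omega]^\omega \times \cantorspace$ has all sections $\borel$, then $A \cap ([X]^\omega \times \cantorspace)$ is $\borel$ for some infinite $X$.
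\end{theorem}

\begin{proof}
By genericity, $T_{n+1} \to T_n$ is the arrow $T_n^+ \to T_n$ for infinitely many $n$. So $A$ is definable from ordinals and a generic branch $c$ of a tame $T$, where $c$ is induced by a generic branch $g \in R$ of $T^+$. For a branch $x$ of $T^+$, let $\ell(x)$ be the set of levels of its entries. Let $\varphi(x,d)$ say that $d$ codes the section at $\ell(x)$ of the set defined in the same way from the branch of $T$ induced by $x$.

In $L$, take an antichain maximal among the conditions $K \in \bbL(T^+)$ for which some name $\dot d$ satisfies $K \Vvdash \varphi(\dot b,\dot d)$. It is countable. Mixing the names gives a $\borel$ function $D$. By Lemma \ref{truth}, $\varphi(x,D(x))$ holds for each generic $x \in R$ for which $\varphi(x,d)$ holds with some $d \in L[x]$.

By Lemma \ref{heredity}, each infinite $x \subseteq g$ is generic and induces $c$. By Theorem \ref{descent}, $D(x)$ codes $A_{\ell(x)}$. Let $X = \ell(g)$. Then $A \cap ([X]^\omega \times \cantorspace)$ is both $\analytic$ and $\coanalytic$.
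\end{proof}

\begin{corollary}
In $W$, every set is Ramsey, and $\BS(I)$ holds for the Ramsey, countable, $E_0$, Miller, and Laver ideals.
\end{corollary}

\begin{proof}
By Theorem \ref{cube}, every subset of $[\omega]^\omega$ is $\borel$ on a cube, and $\borel$ sets are Ramsey \cite{GP}.

For the five ideals, an $I^+$ $\borel$ set $B$ contains, respectively, an Ellentuck neighborhood, a perfect set, a continuous copy of $E_0$, the branches of a superperfect tree, or the branches of a Laver tree (see \cite{Zapletal}). Each gives a $\borel$ injection of $[\omega]^\omega$ into $B$ which sends cubes to $I^+$ sets. Pull the relation back along this injection and apply Theorem \ref{cube}.
\end{proof}

\section{Negative Answer for the Meager and Null Ideals}\label{negative}

An ultrafilter is \emph{nowhere dense} if every function into $\cantorspace$ sends some member to a nowhere dense set. The connection between this notion and Cohen reals, used in the next proof, is due to B{\l}aszczyk and Shelah \cite{BS}.

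\begin{lemma}\label{nocohen}
Tame ultrafilters are nowhere dense, and tame trees add no Cohen reals.
\end{lemma}

\begin{proof}
Suppose the steps of $T$ are nowhere dense, and $x_t = \lim_{u_t} x_s$ in $\cantorspace$ for all $t$. Then each node has a neighborhood on which $s \mapsto x_s$ has nowhere dense range. To build it, list the nodes above the given one, with predecessors first. At stage $n$, choose a nonempty clopen subset of the $n$th basic open set which misses the range so far. Then, if the $n$th node has been included, include most of its successors, with nowhere dense image missing the clopen sets already chosen.

Apply this with $x_t$ the sequence of bits which $t$ purely forces for a name $\dot x$. The neighborhood forces $\dot x$ into a closed nowhere dense set of the ground model. So $T$ adds no Cohen real.

Now let $p$ be tame and $f$ map into $\cantorspace$, and use induction on the rank. If $p$ is principal or selective, $f$ is constant or convergent on a member. Otherwise it suffices to find a closed nowhere dense $F$ and a decomposition $p = \sum_q p_j$, with $j \in \omega$ and $p_j$ of lower rank, such that $f$ is within $2^{-j}$ of $F$ on a member of $p_j$. For then a union of nowhere dense sets $f[Y_j]$, with suitable $Y_j \in p_j$, is locally finite off $F$.

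For a sum, let $F$ be the closure of the points $\lim_{p_j} f$, for $j$ in a suitable member of $q$. For a jump, apply the first paragraph to $x_s = \lim_{w_s} f$ to obtain $F$. Then apply Lemma \ref{announce} to the function sending $k$ to the last $s \leq k$ with $f(k)$ within $2^{-\#s}$ of $x_s$. This function is moving by Fact \ref{laver}(5).
\end{proof}

\begin{theorem}
In $W$, no real is Cohen or random over $L$. If $I$ is the meager or null ideal, then some equivalence relation with $\borel$ classes is $\borel$ on no $I^+$ $\borel$ set, and some set is not $I$-measurable.
\end{theorem}

\begin{proof}
Lemma \ref{nocohen} excludes Cohen reals, and $\sigma$-centered forcing adds no random reals \cite{BJ}. So the $\borel$ sets $N_\alpha$, $\alpha < \omega_1$, which belong to $I$ and are coded in $L$ cover $\cantorspace$. Let $x \mathrel{E} y$ if the first $N_\alpha$ containing $x$ is the first containing $y$. The classes are $\borel$ and belong to $I$.

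Suppose $E$ is $\borel$ on an $I^+$ $\borel$ set. It has uncountably many classes there, so Silver's dichotomy gives a perfect set of inequivalent points. This wellorders the reals, which is impossible since all sets are Ramsey.

Finally, if all sets were $I$-measurable, then $I$ would be closed under wellordered unions, by the Kuratowski--Ulam or Fubini theorem (see \cite[Section 5]{Chan}). The sets $N_\alpha$ show that it is not.
\end{proof}

This completes the proof of the Main Theorem.

\section{Conclusion}

Theorem \ref{cube} selects a code for each section on a cube. The following shows that this is not an instance of a general selection principle.

\begin{proposition}\label{nounif}
In $W$, for each $x \in [\omega]^\omega$ there is a function dominating $L[x]$, but no map on a cube selects such functions.
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{heredity}, since a pseudo-intersection of a selective ultrafilter gives a dominating real.

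Suppose $F$ is a selector on $[X]^\omega$. By Theorem \ref{cube} and \cite{GP}, shrink $X$ so that $F$ is continuous. The finite subsets of $X$ which, as initial segments, do not determine $F(x)(n)$ form a wellfounded tree $U_n$. Since $\omega_1 = \omega_1^L$, there is a wellfounded tree $Z \in L$ of finite sets, for instance a Schreier family, whose restriction to any infinite set has rank above all the $U_n$. Let $f_x(n)$ be the least $m$ with $x \cap [n,m] \notin Z$. Then $f_x \in L[x]$.

A cube is not a countable union of Ramsey null sets. So there are a finite $s$, an infinite $Y$, and $n$ with $\max s < n \leq \min Y$, such that $F(x)(n) \geq f_x(n)$ whenever $x$ is infinite and $s \subseteq x \subseteq s \cup Y$. Comparing ranks, choose $t \in Z$ with $t \subseteq Y$ and $s \cup t \notin U_n$. On the sets $x$ beginning with $s \cup t$, $F(x)(n)$ is constant, while $f_x(n)$ is at least the next element of $x$. This is a contradiction.
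\end{proof}

The construction depends on having an ultrafilter at every node, and it leaves no room for Cohen reals. It does not settle the following.

\begin{question}
Is the conjunction of $\BS(I_\text{Ramsey})$ and $\BS(I_\text{meager})$ consistent with $\mathsf{ZF+DC}$, relative to $\mathsf{ZFC}$?
\end{question}

\begin{question}
Does $\mathsf{ZF+DC}$ prove that $\BS(I_\text{Ramsey})$ follows from the Ramsey property for all sets?
\end{question}

\end{document}
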